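\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hlog}{\mathcal{H}_{\mathrm{log}}}
\newcommand{\Hsyn}{\mathcal{H}_{\mathrm{syn}}}
\newcommand{\Henv}{\mathcal{H}_{\mathrm{env}}}
\newcommand{\Href}{\mathcal{H}_{\mathrm{ref}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
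\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Low-temperature self-correction\\ for perturbed toric codes in an arbitrary environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the four-dimensional toric code, and other local stabilizer codes with loop-like excitations, under a weak few-body perturbation which may also couple the qubits to an environment. The perturbation need not be geometrically local, and nothing is assumed about the Hamiltonian of the environment. The main result states that, at low or zero temperature, quantum information written into the joint equilibrium state survives the exact dynamics for a time exponential in the linear size of the code. The same holds for local Markovian dynamics which preserve that state. The proof combines free-energy thresholds with a Combes-Thomas estimate in the number of violated checks. As an application, we show that the Gibbs state of the perturbed toric code remains long-range entangled.
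\end{abstract}

\section{Introduction}

A passive quantum memory has to withstand both thermal noise and imperfections of its Hamiltonian, and the rigorous theory has mostly treated the two separately. The four-dimensional toric code~\cite{DKLP} stores quantum information for exponentially long times at low temperature, provided its Hamiltonian is exact and the bath is replaced by its Markovian weak-coupling limit~\cite{AHHH}; see also~\cite{CLBT} and the review~\cite{Brown}. At zero temperature and without a bath, the gap and the ground-state degeneracy are stable under local perturbations~\cite{BHM}, a result recently extended beyond Euclidean lattices~\cite{LGAB,DKLOR,YL1}.

The closest result on both effects together is due to Rakovszky, Placke, Breuckmann and Khemani~\cite{RPBK}. They prove slow mixing for weakly perturbed commuting models whose energy barriers are proportional to the number of qubits (see also~\cite{YNL,GKZ}). This excludes the toric code, where a barrier of order $L$ competes with a perturbation of norm $\eps L^4$. Yin and Lucas~\cite{YL2} handle such small barriers in Ising-type magnets by a quantum Peierls argument, for perturbations which respect a symmetry. We know of no proof that the toric code remains self-correcting under a generic perturbation, or at a fixed non-zero coupling to a bath. Both statements are proven here, for memories prepared from thermal equilibrium.

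The method comes from the analysis of the disordered XXZ chain by Beaud and Warzel~\cite{BW} (see also the independent work~\cite{EKS}). There, both the energy of a configuration and the number of hops available to it are proportional to its number of clusters. This yields thresholds for the sectors with many clusters. It then yields a Combes-Thomas estimate~\cite{CT}, proven sector by sector, in which the extensive norm of the hopping term never appears. We let the violated checks in a given set play the part of the clusters, and we replace energy by free energy.

The thresholds, which are elementary in~\cite{BW}, are the main difficulty here. A loop of violated checks is removed by acting on a surface which it bounds, and the naive cost of doing so grows like the area rather than the length. We instead remove the loop by an operator which is dressed so as to commute exactly with almost all terms of the perturbation. No expansion is involved, which is why the environment can be arbitrary.

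\subsection{Model and assumptions}

Let $\Lambda:=(\mathbb{Z}/L\mathbb{Z})^d$ be equipped with the $\ell^\infty$-distance, and let $B(x,r)$ denote its closed balls. Every site carries at most $n_0$ qubits, and $\HH$ is the Hilbert space of all qubits. A \emph{Pauli operator} is, up to a sign, a tensor product of Pauli matrices and identities. Its \emph{weight} is the number of qubits on which it acts. Any two such operators obey $PP'=\sg(P,P')\,P'P$ with a sign which is multiplicative in both arguments.

A stabilizer code is a family $\{g_a\}_{a\in\mathcal{A}}$ of commuting Pauli operators, the \emph{checks}, whose common $+1$ eigenspace $\Hlog$ is non-trivial. Each check is attached to a site and supported within distance $R\geqslant1$ of it, and there are at most $n_0$ checks per site. Distances between checks are those between their sites. The \emph{syndrome} of a Pauli operator is
\[
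 \partial P:=\{a\in\mathcal{A}:\sg(P,g_a)=-1\}\,.
\]
For a syndrome $s$, let $\Pi_s$ project onto the joint eigenspace in which exactly the checks in $s$ equal $-1$. These projections sum to one, and $P\,\Pi_s=\Pi_{s^P}P$, where $s^P:=s\,\triangle\,\partial P$. Two checks are called adjacent if their distance is at most $R$. This defines connected sets of checks and the \emph{components} of a syndrome. Note that $1+\diam\eta\leqslant R|\eta|$ for connected $\eta$.

The number of violated checks in $S\subset\mathcal{A}$ is the operator $N_S:=\sum_{a\in S}(1-g_a)/2$. We consider Hamiltonians on $\HH\otimes\Henv$ of the form
\begin{equation}\label{eq:H}
 H:=N_{\mathcal{A}}+H_{\mathrm{env}}+V\,.
\end{equation}
Here $H_{\mathrm{env}}$ is any self-adjoint operator on a space $\Henv$ of any finite dimension. The choice $\Henv=\mathbb{C}$ describes the perturbed code in isolation. Our standing assumptions involve two constants $\Gamma,w\geqslant1$:
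\begin{itemize}
\item[\textbf{A1}] If $\eta$ is a component of a syndrome and $\diam\eta\leqslant L/\Gamma$, then $\eta$ is the syndrome of a Pauli operator supported within distance $\Gamma(1+\diam\eta)$ of $\eta$.
\item[\textbf{A2}] A Pauli operator with empty syndrome which is supported in $B(x,r)$, $1\leqslant r\leqslant L/\Gamma$, is up to a phase a product of checks attached to sites of $B(x,\Gamma r)$.
\item[\textbf{A3}] $V=\sum_P P\otimes B_P$, where $P$ runs over Pauli operators of weight between $1$ and $w$, and the $B_P$ are self-adjoint operators on $\Henv$. The strength of $V$ is
\[
 \eps:=\max_{\text{qubits }j}\ \sum_{P\text{ acts on }j}\|B_P\|\,.
\]
\end{itemize}
\begin{remark}
Assumption \textbf{A1} expresses that excitations are closed loops or surfaces rather than points, and \textbf{A2} is a form of the topological order conditions of~\cite{BHM}. Both hold for the four-dimensional toric code, see Subsection~\ref{sub:toric}.
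\end{remark}

All constants $C,c,\theta,\dots$ depend only on $d,n_0,R,\Gamma,w$, and $L$ is assumed to exceed such a constant. For a state $\omega$ we write $\omega(O):=\Tr\omega O$ and $\Ent(\omega):=-\Tr\omega\log\omega$. At temperature $T\geqslant0$ we set
\[
 \FF(\omega):=\omega(H)-T\Ent(\omega)\,,\qquad F:=\min_\omega\FF(\omega)\,.
\]
A minimizer is called an \emph{equilibrium state}. It is the Gibbs state if $T>0$ and any ground state if $T=0$.

Violating checks costs free energy, however large the norm of $V$ may be. This is the counterpart of the cluster thresholds in \cite[Lemma~1.1]{BW}.

\begin{lemma}\label{lem:threshold}
Under Assumptions \textbf{A1}-\textbf{A3}, there is a constant $C_0$ such that for all $S\subset\mathcal{A}$ and all states $\omega$ on $\HH\otimes\Henv$:
\begin{equation}\label{eq:threshold}
 \FF(\omega)-F\geqslant\omega(N_S)-C_0(\eps+T)\,|S|\,.
\end{equation}
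\end{lemma}

The proof occupies Section~\ref{sec:erasure}.

\subsection{Main result}

As in~\cite{AHHH}, the stored information is defined through a decoder. For every syndrome $s$ fix a Pauli operator $E_s$ with $\partial E_s=s$. If $s$ is connected and $\diam s\leqslant L/\Gamma$, we choose $E_s$ as in \textbf{A1}. If all components $\eta$ of $s$ have diameter at most $L/\Gamma$, let $\widehat E_s:=\prod_\eta E_\eta$ in some fixed order. Otherwise let $\widehat E_s:=E_s$. Let $\Hsyn$ have an orthonormal basis $\{\delta_s\}$ indexed by the syndromes. The unitary map $\psi\otimes\delta_s\mapsto\widehat E_s\psi$ identifies
\begin{equation}\label{eq:factor}
 \HH=\Hlog\otimes\Hsyn\,.
\end{equation}
The reduced state on $\Hlog$ is what one obtains by measuring the checks and applying $\widehat E_s^*$. To keep track of entanglement we add a finite-dimensional reference system $\Href$, on which the dynamics acts trivially. We write $\sigma_{\mathrm{log}}$ for the restriction of a state $\sigma$ to $\Href\otimes\Hlog$.

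\begin{theorem}\label{thm:main}
Under Assumptions \textbf{A1}-\textbf{A3}, there are constants $\theta,C,c\in(0,\infty)$ such that the following holds whenever $\eps+T\leqslant\theta$. Let $\rho$ be an equilibrium state, and let $\sigma$ be a state on $\Href\otimes\HH\otimes\Henv$ which agrees with $\rho$ on $\Hsyn\otimes\Henv$. Then for all $t\geqslant0$:
\begin{equation}\label{eq:main}
 \bigl\|\bigl(e^{-itH}\sigma e^{itH}\bigr)_{\mathrm{log}}-\sigma_{\mathrm{log}}\bigr\|_1\leqslant C\,(1+t)^{3/2}\,e^{-cL}\,.
\end{equation}
\end{theorem}

The proof has three steps. In Section~\ref{sec:CT}, a Combes-Thomas estimate turns the thresholds into an exponential bound on the probability of large syndromes. The thresholds themselves are established in Section~\ref{sec:erasure}. Section~\ref{sec:storage} converts the static bound into a bound on the dynamics.

\medskip
\noindent Some comments are in order:
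\begin{enumerate}
\item An admissible $\sigma$ is obtained by swapping an arbitrary state into the factor $\Hlog$ of the equilibrated system. This operation and the read-out refer only to~\eqref{eq:factor}. They require no knowledge of $V$, $T$ or the environment.
\item Assumption \textbf{A3} covers perturbations of finite range, two-body interactions with any summable decay, and couplings of all qubits to one common degree of freedom. Norms of this kind appear in threshold theorems for \emph{active} error correction under non-Markovian noise~\cite{TB,AKP}, of which Theorem~\ref{thm:main} is a passive counterpart.
\item No constant depends on $\dim\Henv$ or $H_{\mathrm{env}}$. The environment may be arbitrarily large, gapless, and correlated over long distances and times. No Markov approximation or weak-coupling limit is taken.
\item Thermalization of the perturbed code is often modeled by a quasi-local Lindbladian which preserves its Gibbs state, as in~\cite{CKG}. Such dynamics are treated in Theorem~\ref{thm:lindblad}.
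\item Assumption \textbf{A2} cannot be dropped. The two-dimensional Ising model satisfies \textbf{A1}, but a uniform longitudinal field rotates its logical qubit within a time of order $1/(\eps L^2)$.
\item The theorem does not cover unbounded couplings. Nor does it cover the sudden switching on of $V$ in an unperturbed code state, which injects an extensive amount of energy. See~\cite{PKSC} for obstructions to passive protection out of equilibrium.
\end{enumerate}

\subsection{Relation to the toric code}\label{sub:toric}

The toric code of degree $k$ has one qubit on every $k$-cell of the cubical complex of $\Lambda$. Every $(k-1)$-cell carries the product of $\sigma^x$ over the $k$-cells containing it, and every $(k+1)$-cell carries the product of $\sigma^z$ over its faces. A cell is attached to its lowest corner, so that one may take $n_0=2^d$ and $R=1$. The code stores $\binom{d}{k}$ qubits, and the case $d=4$, $k=2$ is the model of~\cite{DKLP,AHHH}.

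\begin{proposition}\label{prop:toric}
For $2\leqslant k\leqslant d-2$ and $L\geqslant10$, the toric code satisfies \textbf{A1} and \textbf{A2} with $\Gamma=10$.
\end{proposition}

The verification is given in Appendix~\ref{app:toric}. Our estimates also show that topological order at positive temperature, in the spirit of Hastings~\cite{Has}, is stable. Call a state on $\HH$ \emph{short-range} if $\omega(OO')=\omega(O)\,\omega(O')$ whenever the supports of $O$ and $O'$ are at distance at least $L/4$. Examples are all states prepared from a product state, possibly with ancillas, by a circuit of range less than $L/8$.

\begin{corollary}\label{cor:LRE}
Consider a toric code with $2\leqslant k\leqslant d-2$ in the set-up of Theorem~\ref{thm:main}, and let $\rho_\HH$ be the restriction of $\rho$ to the qubits. Every mixture $\omega$ of short-range states satisfies $\|\rho_\HH-\omega\|_1\geqslant\frac16-Ce^{-cL}$.
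\end{corollary}

The proof is found at the end of Section~\ref{sec:storage}.

\section{Controlling violated checks}\label{sec:CT}

Throughout, $m:=n_0(4R+1)^d$ bounds the number of qubits, and the number of checks, within distance $2R$ of a site. The aim of this section is to show that the syndrome of an equilibrium state is locally stochastic, in the terminology of~\cite{Got}.

\begin{theorem}\label{thm:CT}
Let $\eps+T\leqslant\min\{1/(4C_0),1/(16m)\}$ and let $\rho$ be an equilibrium state. Then for all $S\subset\mathcal{A}$:
\begin{equation}\label{eq:CT}
 \sum_{s\supset S}\rho(\Pi_s)\leqslant\delta^{|S|}\,,\qquad
 \delta:=\max\bigl\{e^{-1/(16T)},\,(16m\eps)^{1/(mw)}\bigr\}\,,
\end{equation}
where $e^{-1/(16T)}:=0$ for $T=0$.
\end{theorem}

Fix $S\neq\emptyset$. Let $Q_n$ project onto the sector $N_S\geqslant n$, and set $p_n:=\rho(Q_n)$. As in \cite[Sec.~2]{BW}, we proceed from one sector to the next, using that the threshold and the hopping between sectors are both proportional to the same quantity, here $|S|$. Since the energy of a Gibbs state is extensive, the Schur complement used there is replaced by a variational inequality.

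\begin{lemma}\label{lem:step}
In the set-up of Theorem~\ref{thm:CT}, for all $n\geqslant|S|/2$ with $p_n>0$:
\begin{equation}\label{eq:step}
 \tfrac14|S|\,p_n\leqslant2m\eps|S|\,\sqrt{p_n\,p_{n-mw}}+T\,p_n\log(e/p_n)\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:CT}]
The left side of~\eqref{eq:CT} is $p_{|S|}$, which we may assume to be positive. Let $|S|/2\leqslant n\leqslant|S|$. If $T\log(e/p_n)>|S|/8$, then $T>0$ and
\[
 p_{|S|}\leqslant p_n\leqslant e^{1-|S|/(8T)}\leqslant e^{-|S|/(16T)}\,,
\]
because $T\leqslant1/16$. If this happens for no such $n$, then~\eqref{eq:step} gives $p_n\leqslant(16m\eps)^2p_{n-mw}$ for all of them. We apply this to $n=|S|-imw$ with $0\leqslant i\leqslant|S|/(2mw)$. There are at least $|S|/(2mw)$ such integers $i$, and hence $p_{|S|}\leqslant(16m\eps)^{|S|/(mw)}$.
\end{proof}

The proof of the lemma uses a standard entropy inequality. Let $\{Q^{(i)}\}$ be orthogonal projections summing to one, $p^{(i)}:=\omega(Q^{(i)})$ and $\omega^{(i)}:=Q^{(i)}\omega Q^{(i)}/p^{(i)}$. Since pinching does not decrease the entropy,
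\begin{equation}\label{eq:pinch}
 \sum_ip^{(i)}\Ent(\omega^{(i)})\geqslant\Ent(\omega)+\sum_ip^{(i)}\log p^{(i)}\,,
\end{equation}
where terms with $p^{(i)}=0$ are omitted.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $\rho'$ and $\rho''$ be the normalized compressions of $\rho$ to the ranges of $Q_n$ and $Q_n^\perp$. By Lemma~\ref{lem:threshold}, $\FF(\rho')\geqslant F+|S|/4$, while $\FF(\rho'')\geqslant F=\FF(\rho)$. The binary entropy of $p$ is at most $p\log(e/p)$, so that~\eqref{eq:pinch} yields
\[
 F+\tfrac14|S|\,p_n\leqslant p_n\FF(\rho')+(1-p_n)\FF(\rho'')
 \leqslant F-2\operatorname{Re}\rho(Q_nHQ_n^\perp)+Tp_n\log(e/p_n)\,.
\]
Let $W$ be the sum of those terms of $V$ for which $\partial P$ meets $S$. Each of them acts on one of at most $m|S|$ qubits, whence $\|W\|\leqslant m\eps|S|$. The operator $H-W$ commutes with $N_S$, and each term of $W$ changes $N_S$ by at most $mw$. Therefore $Q_nHQ_n^\perp=Q_nWQ_n^\perp Q_{n-mw}$. The Cauchy-Schwarz inequality bounds its expectation in modulus by $\|W\|\sqrt{p_np_{n-mw}}$.
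\end{proof}

Let $\GG_\lambda$ be the sum of the $\Pi_s$ over all syndromes whose components have diameter at most $\lambda$.

\begin{corollary}\label{cor:large}
There is $\theta>0$ such that for $\eps+T\leqslant\theta$, all equilibrium states and all $\lambda\geqslant1$:
\[
 \rho(1-\GG_\lambda)\leqslant n_0L^d\,e^{-\lambda/R}\,.
\]
\end{corollary}

\begin{proof}
A component of diameter larger than $\lambda$ contains a connected set of $n=\lceil\lambda/R\rceil$ checks. The adjacency graph has degree at most $m$, so there are at most $n_0L^d(em)^n$ such sets. Choose $\theta$ so small that Theorem~\ref{thm:CT} applies with $e^2m\delta\leqslant1$.
\end{proof}

\section{Bound on the cost of erasure}\label{sec:erasure}

We prove Lemma~\ref{lem:threshold} by constructing a channel which erases all violated checks in a given set $S\neq\emptyset$. The channel erases a part $K$ of the syndrome, which is chosen so that every remaining component is small compared with its distance from $K$. A sharp rule for choosing $K$ would be too sensitive to the action of $V$ on borderline components. We therefore use random radii, a device familiar from graph decompositions~\cite{LS}.

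Let $\{\xi_\eta\}$ be independent random variables, indexed by the non-empty connected sets of checks, with
\begin{equation}\label{eq:xi}
 \PP(\xi_\eta\geqslant t)=(\xi_0/t)^\kappa\quad(t\geqslant\xi_0)\,,\qquad\xi_0:=R\Gamma\,,\qquad\kappa:=2d+3\,.
\end{equation}
For a family $\mathcal{O}$ of disjoint connected sets, define $K(\mathcal{O})$ as follows. Start from $K=\emptyset$, and keep adding to $K$ any $\eta\in\mathcal{O}$ with
\begin{equation}\label{eq:rule}
 \dist(\eta,S\cup K)\leqslant\xi_\eta|\eta|
\end{equation}
until none is left. The condition is monotone in $K$. Hence the outcome does not depend on the order, and it increases with $\mathcal{O}$. For a syndrome $s$ we write $K(s)$ for the outcome when $\mathcal{O}$ consists of the components of $s$.

Clearly $K(s)\supset s\cap S$. A component $\eta$ outside $K(s)$ has $R\Gamma|\eta|<\dist(\eta,S)\leqslant L$, so that $\diam\eta<L/\Gamma$. By \textbf{A1} it is a syndrome, and $E_\eta$ is supported near it. It follows that $K(s)$ is a syndrome as well, and we may define the sign
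\begin{equation}\label{eq:chi}
 \chi(s):=\prod_\eta\sg\bigl(E_{K(s)},E_\eta\bigr)\,,
\end{equation}
where $\eta$ runs over the components of $s$ outside $K(s)$. Such dressings by local corrections have been used for logical observables in~\cite{AHHH} and for string operators in~\cite{Cong}. The effect of the erasure on a Pauli operator $P$ will be described by
\begin{equation}\label{eq:phi}
 \varphi_P(s):=\begin{cases}\chi(s)\,\chi(s^P)\,\sg\bigl(E_{K(s)},P\bigr)\,,&\text{if }K(s)=K(s^P)\,,\\0\,,&\text{otherwise.}\end{cases}
\end{equation}
The next lemma bounds the energy and the entropy spent in the erasure by the number of checks involved. It concerns only the auxiliary variables $\xi_\eta$.

\begin{lemma}\label{lem:cost}
There are a constant $C$ and a deterministic function $\nu>0$ on the subsets of $\mathcal{A}$, with $\sum_K\nu(K)\leqslant1$, such that for every syndrome $s$:
\begin{align}
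 \sum_P\|B_P\|\;\PP\bigl(\varphi_P(s)\neq1\bigr)&\leqslant C\eps\,\bigl(|S|+\EE|K(s)|\bigr)\,,\label{eq:energy}\\
 \EE\bigl[-\log\nu(K(s))\bigr]&\leqslant C\,\bigl(|S|+\EE|K(s)|\bigr)\,.\label{eq:entropy}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
We may assume that $S\neq\emptyset$. Fix a realization of $\{\xi_\eta\}$, and set
\[
 Q^{(K)}:=\sum_{s:\,K(s)=K}\Pi_s\,,\qquad M_K:=E_K\Bigl(\sum_s\chi(s)\Pi_s\Bigr)Q^{(K)}\,,\qquad\Phi(\omega):=\sum_KM_K\,\omega\,M_K^*\,,
\]
where $K$ runs over the values of $K(\cdot)$. Each $M_K$ is a unitary times $Q^{(K)}$, so $\Phi$ is a channel. Its adjoint $\Phi^*$ leaves $H_{\mathrm{env}}$ invariant. Since $E_K$ changes the syndrome $s\supset K$ into $s\setminus K$, we have
\[
 \Phi^*(N_{\mathcal{A}})=N_{\mathcal{A}}-\sum_s|K(s)|\,\Pi_s\,.
\]
Moreover, $E_K^*PE_K=\sg(E_K,P)P$ and $P\Pi_s=\Pi_{s^P}P$ imply
\[
 \Phi^*(P\otimes B_P)=\Bigl(P\sum_s\varphi_P(s)\Pi_s\Bigr)\otimes B_P\,.
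\]
As $\varphi_P(s)=\varphi_P(s^P)$, the sum in the last line commutes with $P$. The difference $\Phi^*(P\otimes B_P)-P\otimes B_P$ is thus self-adjoint, has norm at most $2\|B_P\|$, and vanishes on the range of $\Pi_s$ if $\varphi_P(s)=1$. Consequently
\begin{equation}\label{eq:dH}
 \Phi^*(H)-H\leqslant\sum_s\Bigl(-|K(s)|+2\sum_{P:\,\varphi_P(s)\neq1}\|B_P\|\Bigr)\Pi_s\,.
\end{equation}

Let $p^{(K)}:=\omega(Q^{(K)})$. Concavity and unitary invariance of the entropy, \eqref{eq:pinch}, and $\sum_K\nu(K)\leqslant1$ give
\begin{equation}\label{eq:dS}
 \Ent(\Phi(\omega))-\Ent(\omega)\geqslant\sum_Kp^{(K)}\log p^{(K)}\geqslant\sum_Kp^{(K)}\log\nu(K)=\sum_s\omega(\Pi_s)\log\nu(K(s))\,.
\end{equation}
We insert \eqref{eq:dH} and \eqref{eq:dS} into $F\leqslant\FF(\Phi(\omega))$ and average over $\{\xi_\eta\}$. By Lemma~\ref{lem:cost}, with $\vartheta:=2C(\eps+T)$,
\[
 \FF(\omega)-F\geqslant(1-\vartheta)\sum_s\omega(\Pi_s)\,\EE|K(s)|-\vartheta|S|\,.
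\]
If $\vartheta\leqslant1$, the bounds $|K(s)|\geqslant|s\cap S|$ and $N_S\leqslant|S|$ yield~\eqref{eq:threshold} with $C_0=4C$. If $\vartheta>1$, the right side of~\eqref{eq:threshold} is negative and there is nothing to prove.
\end{proof}

We record an elementary fact before proving Lemma~\ref{lem:cost}. Given $s$ and $P$, let $\NN$ be the family of components of $s$ which are not components of $s^P$. Let $\NN'$ be the family of components of $s^P$ which are not components of $s$. A component at distance larger than $R$ from $\partial P$ is common to both syndromes. Hence
\begin{equation}\label{eq:changed}
 \dist(\eta,\partial P)\leqslant R\quad\text{for all }\eta\in\NN\cup\NN'\,,\qquad
 \Bigl(\bigcup\NN\Bigr)\triangle\Bigl(\bigcup\NN'\Bigr)=\partial P\,.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Both estimates are expressed through
\begin{equation}\label{eq:u}
 u_x(s):=\EE\Bigl[\bigl(1+\dist(x,S\cup K(s))\bigr)^{-d-1}\Bigr]\,,\qquad
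 \sum_{x\in\Lambda}u_x(s)\leqslant C\bigl(|S|+\EE|K(s)|\bigr)\,.
\end{equation}
The inequality holds since $(1+|x|)^{-d-1}$ is summable over $\mathbb{Z}^d$.

\medskip
\noindent\textit{1. One qubit, deterministic part.} Let $P$ act on a single qubit at the site $x$. By~\eqref{eq:changed}, every member of $\NN\cup\NN'$ contains a check within distance $2R$ of $x$. Thus $\NN$ and $\NN'$ have at most $m$ members each. Let $n$ be the largest size of a member of $\NN$, with $n:=1$ if $\NN=\emptyset$. Since $|\partial P|\leqslant m$, every $\eta\in\NN\cup\NN'$ satisfies $|\eta|\leqslant2mn$ and lies in $B(x,4Rmn)$.

Let $\mathcal{O}$ be the family of components common to $s$ and $s^P$, and set
\[
 K^\circ:=K(\mathcal{O})\,,\qquad D:=\dist(x,S\cup K^\circ)\,,\qquad\xi^*:=\max\bigl(\{\xi_0\}\cup\{\xi_\eta:\eta\in\NN\cup\NN'\}\bigr)\,.
\]
We claim that
\begin{equation}\label{eq:claim}
 D>6\Gamma^2Rmn\,\xi^*\quad\Longrightarrow\quad\varphi_P(s)=1\,.
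\end{equation}
Indeed, under this condition every $\eta\in\NN\cup\NN'$ has
\[
 \dist(\eta,S\cup K^\circ)\geqslant D-4Rmn>2mn\,\xi^*\geqslant\xi_\eta|\eta|\,.
\]
None of them is added by the rule~\eqref{eq:rule}, so $K(s)=K(s^P)=K^\circ$. The common components cancel in $\chi(s)\chi(s^P)$, and therefore
\[
 \varphi_P(s)=\sg(E_{K^\circ},G)\,,\qquad G:=P\prod_{\eta\in\NN\cup\NN'}E_\eta\,.
\]
By~\eqref{eq:changed}, $G$ has empty syndrome. By \textbf{A1}, it is supported in $B(x,r)$ with $r:=6\Gamma Rmn$. Since $\Gamma r<D\leqslant L$, Assumption \textbf{A2} applies. It shows that $G$ is, up to a phase, a product of checks in $B(x,\Gamma r)$. None of these belongs to $K^\circ$, so they all commute with $E_{K^\circ}$. This proves~\eqref{eq:claim}.

\medskip
\noindent\textit{2. One qubit, averaging.} The variable $D$ is independent of the $\xi_\eta$ with $\eta\in\NN\cup\NN'$. By \eqref{eq:xi} and \eqref{eq:claim},
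\begin{equation}\label{eq:bad}
 \PP\bigl(\varphi_P(s)\neq1\bigr)\leqslant C\,\EE\Bigl[\Bigl(\frac{n}{n+D}\Bigr)^{\kappa}\Bigr]\,.
\end{equation}
If $\NN=\emptyset$, then $n=1$ and $K^\circ=K(s)$, so the right side is at most $Cu_x(s)$. Otherwise pick $\eta_1\in\NN$ with $|\eta_1|=n$. It is added to $K(s)$ as soon as $\xi_{\eta_1}n\geqslant D+2R$, whence
\[
 \PP\bigl(\eta_1\subset K(s)\bigr)\geqslant(2R)^{-\kappa}\,\EE\Bigl[\Bigl(\frac{n}{n+D}\Bigr)^{\kappa}\Bigr]\,.
\]
On this event $\dist(x,K(s))\leqslant2R$, so its probability is at most $(1+2R)^{d+1}u_x(s)$. In both cases, and for every syndrome $s$,
\begin{equation}\label{eq:one}
 \PP\bigl(\varphi_P(s)\neq1\bigr)\leqslant C\,u_x(s)\,.
\end{equation}

\noindent\textit{3. Several qubits.} Let $P=P_1\cdots P_v$ with $v\leqslant w$, where $P_i$ acts on one qubit at the site $x_i$. Put $s_0:=s$ and $s_i:=s_{i-1}^{P_i}$. If $\varphi_{P_i}(s_{i-1})=1$ for all $i$, then all $K(s_i)$ coincide, and multiplying these identities gives $\varphi_P(s)=1$.

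Next, $K(s_i)\neq K(s_{i-1})$ implies $\varphi_{P_i}(s_{i-1})\neq1$. By~\eqref{eq:one}, every site $y$ therefore satisfies
\[
 u_y(s_i)\leqslant u_y(s_{i-1})+Cu_{x_i}(s_{i-1})\,.
\]
The sums $U_i:=\sum_{l=1}^vu_{x_l}(s_i)$ thus obey $U_i\leqslant(1+Cw)U_{i-1}$, and another use of~\eqref{eq:one} gives
\[
 \PP\bigl(\varphi_P(s)\neq1\bigr)\leqslant C\sum_{i=1}^vU_{i-1}\leqslant C'\sum_{l=1}^vu_{x_l}(s)\,.
\]
Multiplying by $\|B_P\|$ and summing over $P$, we obtain~\eqref{eq:energy} from \textbf{A3} and~\eqref{eq:u}.

\medskip
\noindent\textit{4. Entropy.} Take $\nu$ from Lemma~\ref{lem:forest}. We apply that lemma to the components of $K(s)$, in the order in which they are added, with the distances~\eqref{eq:rule}. Since $\log(1+\xi_\eta|\eta|)\leqslant\log\xi_\eta+|\eta|$, this gives
\begin{equation}\label{eq:code}
 -\log\nu(K(s))\leqslant|S|+C|K(s)|+(d+1)\sum_{\eta\subset K(s)}\log\xi_\eta\,,
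\end{equation}
where the sum is over components of $s$.

Fix a component $\eta$. Let $K^\eta\subset K(s)$ be the outcome of~\eqref{eq:rule} for the other components, and set $D_\eta:=\dist(\eta,S\cup K^\eta)$. This variable is independent of $\xi_\eta$, and $\eta\subset K(s)$ if and only if $\xi_\eta\geqslant t_\eta:=\max\{\xi_0,D_\eta/|\eta|\}$. Conditionally on $D_\eta$, this event has probability $\pi_\eta:=(\xi_0/t_\eta)^\kappa$, and
\[
 \EE\bigl[1_{\{\eta\subset K(s)\}}\log\xi_\eta\,\big|\,D_\eta\bigr]=\pi_\eta\bigl(\log t_\eta+\kappa^{-1}\bigr)\,.
\]
If $D_\eta\leqslant|\eta|^2$, the right side is at most $C\pi_\eta|\eta|$. Otherwise $t_\eta\geqslant\sqrt{D_\eta}$, and it is at most $Ct_\eta^{1-\kappa}\leqslant C'(1+D_\eta)^{-d-1}$ by the choice of $\kappa$. As $D_\eta\geqslant\dist(\eta,S\cup K(s))$ and the components are disjoint,
\[
 \EE\sum_{\eta\subset K(s)}\log\xi_\eta\leqslant C\,\EE|K(s)|+Cn_0\sum_{x\in\Lambda}u_x(s)\,.
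\]
Together with \eqref{eq:u} and \eqref{eq:code}, this proves~\eqref{eq:entropy}.
\end{proof}

\section{From syndromes to storage times}\label{sec:storage}

It is known that a small equilibrium weight of undecodable syndromes implies slow relaxation, see~\cite{AHHH,CLBT,RPBK}. We need a version which covers unitary as well as dissipative dynamics, and whose constants do not involve the environment. Set
\[
 \ell:=\frac{L}{13\cdot8^{2w}\,\Gamma^2}\,,
\]
and recall that $L$ is large, so that $\ell\geqslant R$. Call an operator on $\HH\otimes\Henv$ \emph{local} if the qubits on which it acts can be covered by $w$ balls of radius $\ell$. Its action on $\Henv$ is unrestricted. We consider generators of the form
\begin{equation}\label{eq:L0}
 \LL_0(\omega)=-i\Bigl[H_{\mathrm{env}}+\sum_\alpha A_\alpha,\omega\Bigr]+\sum_\alpha\Bigl(J_\alpha\omega J_\alpha^*-\tfrac12\{J_\alpha^*J_\alpha,\omega\}\Bigr)
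\end{equation}
with local $A_\alpha=A_\alpha^*$ and $J_\alpha$, and we let $\Theta\geqslant\sum_\alpha(\|A_\alpha\|+\|J_\alpha\|^2)$. Below, $\|\cdot\|_\diamond$ is the completely bounded trace norm.

\begin{theorem}\label{thm:lindblad}
Let $\rho$ and $\sigma$ be as in Theorem~\ref{thm:main}, with $\theta$ from Corollary~\ref{cor:large}. Let $\LL$ generate a semigroup of channels on $\HH\otimes\Henv$. Suppose that $\LL(\rho)=0$ and $\|\LL-\LL_0\|_\diamond\leqslant\zeta\Theta$ for some $\LL_0$ as in~\eqref{eq:L0}. Then for all $t\geqslant0$:
\[
 \bigl\|\bigl(e^{t\LL}\sigma\bigr)_{\mathrm{log}}-\sigma_{\mathrm{log}}\bigr\|_1\leqslant C\,(1+\Theta t)^{3/2}\bigl(e^{-cL}+\sqrt\zeta\,\bigr)\,.
\]
\end{theorem}

The parameter $\zeta$ allows for quasi-local generators. It measures the error made by truncating their terms to balls whose radius is a fixed fraction of $L$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
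The generator $\LL=-i[H,\cdot\,]$ annihilates $\rho$ and is of the form~\eqref{eq:L0}. We may thus take $\zeta=0$ and $\Theta=n_0L^d(1+\eps)$. The power of $L$ is absorbed by decreasing $c$.
\end{proof}

For an operator $O$, let $\widetilde O$ be its normalized partial trace over $\Hlog$ in~\eqref{eq:factor}, extended by the identity on $\Hlog$. Then $\|\widetilde O\|\leqslant\|O\|$, and $O\mapsto\widetilde O$ commutes with taking adjoints. On syndromes with small components, local operators do not act on the logical factor.

\begin{lemma}\label{lem:local}
If $O$ is local and $\ell\leqslant\lambda\leqslant8^w\ell$, then $O\,\GG_\lambda=\widetilde O\,\GG_\lambda=\GG_{8^w\lambda}\,O\,\GG_\lambda$.
\end{lemma}

\begin{proof}
Let $P$ be a Pauli operator supported in one ball $B(x,\ell)$. Suppose the components of $s$ have diameter at most $\lambda'$, where $\ell\leqslant\lambda'\leqslant8^{2w}\ell$. By~\eqref{eq:changed}, all members of $\NN$, and hence all members of $\NN'$, lie in $B(x,4\lambda')$. The components of $s^P$ therefore have diameter at most $8\lambda'\leqslant L/\Gamma$.

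Up to a phase, $\widehat E_{s^P}^*P\widehat E_s$ equals $P\prod_{\eta\in\NN\cup\NN'}E_\eta$. This operator has empty syndrome and is supported in $B(x,13\Gamma\lambda')$, where $13\Gamma\lambda'\leqslant L/\Gamma$. By \textbf{A2} it acts as a scalar $z$ on $\Hlog$. In other words,
\[
 P(\psi\otimes\delta_s)=z\,\psi\otimes\delta_{s^P}\qquad\text{for all }\psi\in\Hlog\,.
\]
A local $O$ is a sum of products of $w$ such Pauli operators, tensored with operators on $\Henv$. Applying the above $w$ times shows that $O\GG_\lambda$ acts as the identity on the factor $\Hlog$ and has its range in that of $\GG_{8^w\lambda}$. Since $\GG_\lambda$ acts on $\Hsyn$ only, taking the partial trace gives $O\GG_\lambda=\widetilde O\GG_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lindblad}]
We may assume $\zeta\leqslant1$. Write $\GG:=\GG_\ell$ and $p:=\rho(1-\GG)$, so that $p\leqslant Ce^{-cL}$ by Corollary~\ref{cor:large}. Let $\widetilde\LL$ be obtained from~\eqref{eq:L0} by replacing $A_\alpha,J_\alpha$ with $\widetilde A_\alpha,\widetilde J_\alpha$. It generates channels which act on $\Hsyn\otimes\Henv$ only. By Lemma~\ref{lem:local},
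\[
 A_\alpha\GG=\widetilde A_\alpha\GG\,,\qquad J_\alpha\GG=\widetilde J_\alpha\GG\,,\qquad
 J_\alpha^*J_\alpha\GG=J_\alpha^*\,\GG_{8^w\ell}\,J_\alpha\GG=\widetilde J_\alpha^*\widetilde J_\alpha\GG\,.
\]
Hence $\LL_0-\widetilde\LL$ annihilates $\GG\omega\GG$ for every state $\omega$, also in the presence of $\Href$. Moreover, $\|\LL_0-\widetilde\LL\|_\diamond\leqslant4\Theta$, since $H_{\mathrm{env}}$ cancels, and $\|\omega-\GG\omega\GG\|_1\leqslant2\sqrt{\omega(1-\GG)}$. We conclude that
\begin{equation}\label{eq:gen}
 \bigl\|(\LL-\widetilde\LL)\,\omega\bigr\|_1\leqslant\Theta\bigl(\zeta+8\sqrt{\omega(1-\GG)}\,\bigr)\,.
\end{equation}

Let $\tau:=\Theta t$ and $0\leqslant t'\leqslant t$. From $\LL\rho=0$ and~\eqref{eq:gen},
\[
 \bigl\|e^{t'\widetilde\LL}\rho-\rho\bigr\|_1\leqslant t'\,\|\widetilde\LL\rho\|_1\leqslant\tau\bigl(\zeta+8\sqrt p\,\bigr)\,.
\]
The states $\sigma$ and $\rho$ agree on $\Hsyn\otimes\Henv$, which is where $\widetilde\LL$ and $\GG$ act. Therefore
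\[
 \bigl(e^{t'\widetilde\LL}\sigma\bigr)(1-\GG)=\bigl(e^{t'\widetilde\LL}\rho\bigr)(1-\GG)\leqslant p+\tau\bigl(\zeta+8\sqrt p\,\bigr)\,.
\]
Duhamel's formula and~\eqref{eq:gen} now give
\[
 \bigl\|e^{t\LL}\sigma-e^{t\widetilde\LL}\sigma\bigr\|_1\leqslant\int_0^t\bigl\|(\LL-\widetilde\LL)\,e^{t'\widetilde\LL}\sigma\bigr\|_1\,\mathrm{d}t'
 \leqslant C(1+\tau)^{3/2}\bigl(p^{1/4}+\sqrt\zeta\,\bigr)\,.
\]
The claim follows because $(e^{t\widetilde\LL}\sigma)_{\mathrm{log}}=\sigma_{\mathrm{log}}$.
\end{proof}

It remains to prove the statement on entanglement. We apply the argument of~\cite{BHV} to dressed logical operators.

\begin{proof}[Proof of Corollary~\ref{cor:LRE}]
Consider the $k$-cells spanned by the first $k$ coordinate directions. Let $X_1,X_2$ be the products of $\sigma^x$ over those with fixed $(x_1,\dots,x_k)$, for two values at distance $\lfloor L/2\rfloor$. Define $Z_1,Z_2$ likewise, with $\sigma^z$ and fixed $(x_{k+1},\dots,x_d)$. These operators commute with all checks. On $\Hlog$ we have $X_1=X_2=:X$ and $Z_1=Z_2=:Z$, with $XZ=-ZX$. Set
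\[
 X_i':=X_i\sum_s\Bigl(\prod_\eta\sg(X_i,E_\eta)\Bigr)\Pi_s\,,
\]
where $\eta$ runs over the components of $s$ of diameter at most $\ell$. This is a self-adjoint unitary which commutes with $\GG_\ell$ and equals $X\otimes1$ on its range. Only components for which $E_\eta$ overlaps $X_i$ contribute. Thus $X_i'$ is supported within distance $5\Gamma\ell\leqslant L/16$ of $X_i$.

Let $\omega$ be short-range and $b:=\omega(1-\GG_\ell)$. Then
\[
 1-2b\leqslant\omega(X_1'X_2')=\omega(X_1')\,\omega(X_2')\leqslant\omega(X\otimes1)^2+4b\,,
\]
and the same holds for $Z$. Since $X$ and $Z$ anticommute, $\omega(X\otimes1)^2+\omega(Z\otimes1)^2\leqslant1$, which forces $b\geqslant1/12$. This lower bound passes to mixtures, whereas $\rho(1-\GG_\ell)\leqslant Ce^{-cL}$ by Corollary~\ref{cor:large}.
\end{proof}

\appendix

\section{Forests and summability}

The following tree bound shows that the possible erased sets have small entropy. It plays the part of the summability lemma for clustered configurations in \cite[App.~B]{BW}.

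\begin{lemma}\label{lem:forest}
For $\emptyset\neq S\subset\mathcal{A}$ there is a function $\nu>0$ on the subsets of $\mathcal{A}$, with $\sum_K\nu(K)\leqslant1$, which has the following property. If $K$ is a disjoint union of connected sets $\eta_1,\dots,\eta_v$ with $\dist(\eta_i,S\cup\eta_1\cup\dots\cup\eta_{i-1})\leqslant r_i$, then
\[
 -\log\nu(K)\leqslant|S|+C|K|+(d+1)\sum_{i=1}^v\log(1+r_i)\,.
\]
\end{lemma}

\begin{proof}
Let $\gamma(a,a'):=c\,(1+\dist(a,a'))^{-d-1}$, with $c$ so small that $\sum_{a'}\gamma(a,a')\leqslant1/e$ for all $a$ and $L$. A \emph{forest} on $K$ assigns to every $a\in K$ a parent, which lies in $K$ or in a disjoint copy of $S$, in such a way that no cycles occur. Its weight is the product of $\gamma$ over all pairs of child and parent. Let $\nu(K)$ be $e^{-|S|}$ times the total weight of the forests on $K$.

Let $y_h$ be the largest total weight of the trees of height at most $h$ with a given root. Then $y_0=1$ and
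\[
 y_{h+1}\leqslant\max_a\prod_{a'}\bigl(1+\gamma(a,a')\,y_h\bigr)\leqslant e^{y_h/e}\,,
\]
so that $y_h\leqslant e$ for all $h$. A forest consists of one tree for each of the $|S|$ roots, and hence $\sum_K\nu(K)\leqslant1$.

For the lower bound on $\nu(K)$ we keep a single forest. It joins one check of $\eta_i$ to $S\cup\eta_1\cup\dots\cup\eta_{i-1}$ by an edge of length at most $r_i$, and it spans $\eta_i$ by edges of length at most $R$.
\end{proof}

\section{Proof of relation to the toric code}\label{app:toric}

\begin{proof}[Proof of Proposition~\ref{prop:toric}]
All chains have coefficients in $\mathbb{Z}_2$. We use two facts, valid for $j\geqslant1$ and integers $0\leqslant r\leqslant L/10$.
\begin{enumerate}
\item[(i)] A $j$-cycle whose cells are attached to sites of $B(x,r)$ is the boundary of a chain attached to sites of $B(x,r+1)$.
\item[(ii)] A $(d-j)$-cocycle whose cells are attached to sites of $B(x,r)$ is the coboundary of a cochain attached to sites of $B(x,r+1)$.
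\end{enumerate}
In (i), the cycle lies in the cube $x+[-r,r+1]^d$, which is a contractible subcomplex because $2r+1<L$. In (ii), the cocycle is a $j$-cycle of the dual complex in the cube $x+[-r-\frac12,r+\frac12]^d$, and the same argument applies.

Up to a phase, a Pauli operator is a product of $\sigma^z$ over a $k$-chain and of $\sigma^x$ over a $k$-cochain. Its syndrome consists of the boundary of the former, a $(k-1)$-cycle, and the coboundary of the latter, a $(k+1)$-cocycle. The $(k-1)$-cells containing a given $(k-2)$-cell are pairwise adjacent, and so are the faces of a given $(k+2)$-cell. Every component of a syndrome thus again consists of a $(k-1)$-cycle and a $(k+1)$-cocycle. Since $k-1\geqslant1$ and $d-k-1\geqslant1$, facts (i) and (ii) with $r=\diam\eta$ give \textbf{A1}.

If the syndrome is empty, the $k$-chain is a cycle and the $k$-cochain is a cocycle. By (i) and (ii) they are a local boundary and a local coboundary. The operator is then a product of nearby checks, which is \textbf{A2}.
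\end{proof}

\end{document}
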